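\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill\rule{1.2ex}{1.2ex}\par\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.} }

\begin{document}

\title{Singular sets of energy minimizing maps are smooth\\
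off a set of lower topological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u$ be an energy minimizing map from a Riemannian $m$-manifold to a compact real-analytic manifold. We prove that its singular set is a smooth submanifold of dimension $m-3$, apart from a closed set of topological dimension at most $m-4$. Nothing is assumed about the tangent maps; in particular, their Jacobi fields need not be integrable. The same method shows that the singular set of a stable minimal hypersurface of dimension $n$ is a smooth $(n-7)$-manifold, apart from a closed set of topological dimension at most $n-8$. In that setting, examples of L.~Simon show that `topological' cannot be replaced by `Hausdorff'.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a smooth Riemannian manifold of dimension $m$ and $N$ a compact real-analytic Riemannian manifold, both without boundary. A map $u\in W^{1,2}_{\rm loc}(M,N)$ is called \emph{(energy) minimizing} if, in a neighbourhood of each point, it minimizes
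$$
E(u)={\textstyle\frac12}\int |du|^2\,v_g
$$
among maps with the same boundary values. Such a map is smooth outside a closed set $\Sing u$ of Hausdorff dimension at most $m-3$ \cite{SU}. Its \emph{density} $\Theta_u(z)$ is the limit as $\rho\to0$ of
$$
\Theta_u(z,\rho)=\rho^{2-m}\int_{B_\rho(z)}|du|^2\,v_g\,.
$$
The limits of sequences of blow-ups of $u$ at $z$ are its \emph{tangent maps}. They are \emph{cones}, by which we mean minimizing maps on Euclidean space which are homogeneous of degree zero.

Fix an integer $k$, with $3\le k\le m$, such that every cone $\R^{k-1}\to N$ is constant, and put $l=m-k$. \emph{The choice $k=3$ is possible for every $N$.} A \emph{cylinder} is a non-constant cone which, in suitable orthonormal coordinates, has the form
$$
\Phi(x,y)=\varphi(x/|x|)\qquad (x\in\R^k,\ y\in\R^l).
$$
Its \emph{link} $\varphi:S^{k-1}\to N$ is a smooth harmonic map, and its \emph{axis} is the plane $x=0$. Let $J$ be the Jacobi operator of $\varphi$, with the sign for which the second variation of energy is $\int\langle Jw,w\rangle$. A Jacobi field $w\in\ker J$ is \emph{integrable} if it is the derivative of a family of harmonic maps.

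The known route to higher differentiability of $\Sing u$ passes through convergence to the tangent maps at a power rate, and so requires integrability. This is one of the reasons why L.~Lemaire and J.C.~Wood \cite{LW1} studied the Jacobi fields along harmonic $2$-spheres in $\CP^2$. Our main result holds for every $N$, whether or not the Jacobi fields are integrable. Here $\dim$ denotes topological (covering) dimension, with $\dim\emptyset=-1$.

\begin{thm}\label{thm:main}
Let $u:M\to N$ be a minimizing map. Then $\Sing u$ is the disjoint union of a $C^\infty$ embedded submanifold\/ $\Sigma$ of dimension $l$ and a closed set $Z$ with $\dim Z\le l-1$. On $\Sigma$ the density is locally constant, and at each point of\/ $\Sigma$ the tangent map is unique.
\end{thm}

There is a companion result for the area. By a \emph{stable minimal hypersurface} we mean a smooth embedded minimal hypersurface $S$ of dimension $n$, of locally finite area, which is stable near each point of the ambient manifold and satisfies $\cH^{n-2}(\overline S\setminus S)=0$. We include in $S$ all points at which $\overline S$ is smooth, and write $\Sing S=\overline S\setminus S$. Area minimizing hypersurfaces are examples.

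\begin{thm}\label{thm:area}
Let $S$ be a stable minimal hypersurface in a smooth Riemannian manifold of dimension $n+1\ge8$. Then $\Sing S$ is the disjoint union of a $C^\infty$ embedded submanifold\/ $\Sigma$ of dimension $n-7$ and a closed set $Z$ with $\dim Z\le n-8$. On $\Sigma$ the density is locally constant, and at each point of\/ $\Sigma$ the tangent cone is unique.
\end{thm}

We go on to discuss (i) some consequences, (ii) earlier work, and (iii) the way in which integrability is avoided.

\vspace{3mm}

For a minimizing map on a $4$-manifold, or a stable minimal hypersurface in a $9$-manifold, the theorems say that \emph{the singular set consists of smooth curves and a totally disconnected closed set}. In any dimension, \emph{a topological $l$-disc contained in $\Sing u$ is smooth on a dense open subset, and near that subset there are no other singular points}. Indeed, $Z$ contains no non-empty open subset of the disc, and we can apply invariance of domain.

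Say that $z$ is a \emph{topological singularity} of $u$ if, for each neighbourhood $B$ of $z$, there is a continuous map $\gamma:S^2\to B\setminus\Sing u$ such that $u\circ\gamma$ is not null-homotopic.

\begin{cor}\label{cor:top}
Take $k=3$. Then every topological singularity lies in the closure of\/ $\Sigma$.
\end{cor}

When the cylinders are known, we can say more about $Z$. The following uses the classification by M.~Gianocca, A.~Guerra and D.~Ziener \cite{GGZ}, and sharpens \cite[Corollary 1.5]{LW1}.

\begin{cor}\label{cor:CP}
If $N$ is a complex projective space with the Fubini--Study metric and $k=3$, then $Z$ can be taken to have Hausdorff dimension at most $m-4$.
\end{cor}

\vspace{3mm}

The earlier results closest to ours are these.
\begin{enumerate}
\item[a)] The singular set of a minimizing map is countably rectifiable. This is due to L.~Simon \cite{Si95} for real-analytic targets, and to A.~Naber and D.~Valtorta \cite{NV1} for all targets, together with local finiteness of its $(m-3)$-dimensional measure; see \cite{NV2} for the area. Rectifiability does not exclude, for instance, a nowhere smooth Lipschitz graph.

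\item[b)] For maps from $B^4$ to $S^2$, R.~Hardt and F.-H.~Lin \cite{HL} proved that the singular set consists locally of finitely many points and H\"older curves. F.-H.~Lin and C.Y.~Wang \cite{LiW} treated maps from $B^5$ to $S^3$. For general targets, M.~Mi\'skiewicz \cite{Mi} showed that a part of the singular set, selected by the homotopy class and the density of the tangent maps, is a H\"older manifold.

\item[c)] For minimal submanifolds, Simon \cite{Si93} proved $C^{1,\alpha}$ results on the singular set near cylindrical cones satisfying an integrability condition. The parallel statement for maps is reported in \cite{LW1}, where integrability is established for $\CP^2$. However, integrability fails along some harmonic $2$-spheres even in $S^3$ \cite{LW2}, and without it the convergence to a tangent map may be only logarithmic \cite{AS,GW}.

\item[d)] For $n\ge8$, every closed set $K\subset\R^{n-7}$ is the singular set of a stable minimal hypersurface for some smooth metric on $\R^{n+1}$ (Simon \cite{Si23}).
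\end{enumerate}

In d), the set $Z$ contains the boundary of $K$. So $Z$ can have topological dimension $n-8$, and it can have positive $\cH^{n-7}$ measure. In this sense Theorem \ref{thm:area} is sharp. We do not know whether $\cH^l(Z)$ can be positive in Theorem \ref{thm:main}, and we make no claim about uniqueness of tangent maps on $Z$.

\vspace{3mm}

Our proof separates the behaviour of $u$ \emph{along} the singular set from its behaviour as we \emph{approach} the singular set. The latter may be very slow, and we control it only by the {\L}ojasiewicz--Simon inequality \cite{Si83}. For the former, we compare $u$ with its own translates, in a norm which allows a small negative power of the distance to the axis. No non-zero Jacobi field along a cylinder has finite norm, so that $\ker J$ plays no role.

Several of the tools are familiar from other problems. The change of coordinates in Section 2 serves the same purpose as the hodograph transform in \cite{KNS}. The weighted estimate is in the spirit of R.~Mazzeo's edge theory \cite{Ma}, and is proved by scaling as in \cite{Si97}. Using a localized translation as a parameter is a device from \cite{An,EPS}.

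Section 2 recalls the standard theory and introduces our coordinates. In Section 3 we deduce Theorem \ref{thm:main} from a local theorem, and divide the proof of that into five steps. The linear estimate is proved in Section 4 and the steps in Section 5. Section 6 deals with Theorem \ref{thm:area}, and Section 7 with the two corollaries.

\section{Cylinders and moving polar coordinates}

When $l=0$ the singular set is discrete, and Theorem \ref{thm:main} is contained in \cite{SU,Si83}. So we assume that $l\ge1$. We write $g_0$ for the Euclidean metric, and regard $N$ as a submanifold of a Euclidean space. For (A)--(C) below, see \cite{SU,Lu,SiB}.
\begin{enumerate}
\item[(A)] For a metric $g$ near $g_0$ on a ball, $e^{c\rho}\Theta_u(z,\rho)$ is non-decreasing in $\rho$, where $c\to0$ as $g\to g_0$. The density is zero at regular points, and is bounded below by a positive constant at singular points.

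\item[(B)] Let $u_i$ be minimizing for smoothly convergent metrics, with locally bounded energy. Then a subsequence converges in $W^{1,2}_{\rm loc}$ to a minimizing map $u$. The convergence is smooth away from $\Sing u$, and $\limsup\Theta_{u_i}(z_i)\le\Theta_u(z)$ whenever $z_i\to z$.

\item[(C)] A minimizing map on $(\R^m,g_0)$ with $\Theta(0,\rho)$ independent of $\rho$ is a cone. A cone $\Psi$ is invariant under translation along any $z$ with $\Theta_\Psi(z)\ge\Theta_\Psi(0)$. A non-constant cone is invariant in at most $l$ independent directions, and is a cylinder if there are $l$ of them. A cone is real-analytic on its regular set, and that set is connected.

\item[(D)] (\cite[Theorem 3]{Si83}.) Let $\varphi$ be the link of a cylinder, and put $\cE(f)=E(\exp_\varphi f)$ for sections $f$ of $\varphi^{-1}TN$. There is $\theta\in(0,\frac12]$ such that, for all $f$ sufficiently small in $C^3$,
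$$
|\cE(f)-\cE(0)|^{1-\theta}\le C\|\operatorname{grad}\cE(f)\|_{L^2}\,.
$$

\item[(E)] (\cite{NV1}.) For $\ep>0$, consider the set of points at which no rescaling of $u$, below a fixed scale, is within $\ep$ in $L^2(B_1)$ of a homogeneous map invariant in $l+1$ directions. This set is countably $l$-rectifiable and has locally finite $\cH^l$ measure.
\end{enumerate}

By (B) and (C), each compact part of $\Sing u$ lies in the set described in (E) for some $\ep$. Thus $\Sing u$ is countably $l$-rectifiable, with locally finite measure.

\begin{lem}\label{lem:axis}
At $\cH^l$-almost every point $z$ of\/ $\Sing u$, this set has an approximate tangent plane $V$, and every tangent map is a cylinder with axis $V$. At such a point, in a chart, ${\rm dist}(z'-z,V)=o(|z'-z|)$ for $z'\in\Sing u$.
\end{lem}

\pf At almost every $z$, the plane $V$ exists and $\Theta_u$ is approximately continuous on $\Sing u$. Then (B) shows that any tangent map has density at least $\Theta_u(z)$ at all points of $V$, and (C) applies. The last assertion holds because, by (B), limits of singular points of the blow-ups lie in $V$. \eop

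Now fix a cylinder $\Phi(x,y)=\varphi(x/|x|)$, and set
$$
L=S^{k-1},\qquad \cV=\varphi^{-1}TN,\qquad b=k-2 .
$$
For $a\in\R^k$, let $T_a=d\varphi(a^\top)$, where $a^\top$ is the part of $a$ tangent to $L$. This section of $\cV$ is the derivative of $\Phi$ in the direction $a$, so it is non-zero for $a\ne0$. Hence the symmetric matrix $A$ defined by $a\cdot Aa=\int_L|T_a|^2$ is invertible.

Let $\HH=\{(r,y):r>0,\ y\in\R^l\}$. We write $D=(\pa_r,\pa_y)$ and $\Delta$ for the Euclidean gradient and Laplacian $\pa_r^2+\Delta_y$ on $\HH$, and
$$
\nabla=(r\pa_r,\ r\pa_y,\ \nabla^L)
$$
for the scale-invariant derivatives on $\HH\times L$. For a function or section $f$, let $|f|_j(r,y)$ be its $C^{j,1/2}$ norm on $B\times L$, where $\HH$ has the hyperbolic metric and $B$ is the ball of radius $1/10$ about $(r,y)$.

We say that a function $\xi(r,y)\in\R^k$ and a section $w(r,y,\cdot)$ of $\cV$ \emph{represent} $u$ if
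\begin{equation}\label{eq:rep}
u\bigl(\xi(r,y)+r\omega,\,y\bigr)=v(r,y,\omega):=\exp_{\varphi(\omega)}w(r,y,\omega)\qquad(\omega\in L).
\end{equation}
We put $U=(D\xi,w)$; this is unchanged by dilations of the domain. When $|\xi_r|<1$, the spheres in \eqref{eq:rep} are nested, and $(r,y,\omega)$ are coordinates. The pair $(\xi,w)$ is \emph{centred} if
\begin{equation}\label{eq:centred}
\int_L\langle w(r,y,\cdot),T_a\rangle=0\quad\text{for all } a\in\R^k .
\end{equation}

\begin{lem}\label{lem:centre}
There is $\kappa\in(0,\frac1{10})$ with the following property. Let $\eta>0$ and $z_0=(x_0,y_0)$. Suppose that $u(z_0+r_0\,\cdot)$ is smooth and sufficiently $C^5$-close to $\Phi$, depending on $\eta$, on the set $\{|x|\ge\kappa/10,\ |z|\le3\}$. Then, for $(r,y)$ near $(r_0,y_0)$, there is exactly one $\xi$ with $|\xi-x_0|<\kappa r_0$ for which \eqref{eq:centred} holds. It is smooth in $(r,y)$, and at $(r_0,y_0)$ we have
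$$
|\xi-x_0|\le\eta r_0\,,\qquad |\nabla^jU|\le\eta\quad(j\le3).
$$
The higher derivatives of $U$ are bounded in terms of those of $u(z_0+r_0\,\cdot)$.
\end{lem}

\pf Take $z_0=0$ and $r_0=1$. For $u=\Phi$ and $r=1$, the left-hand side of \eqref{eq:centred} vanishes at $\xi=0$, and its derivative in $\xi$ there is $A$. Apply the implicit function theorem. \eop

\begin{defn}
Let $u$ be minimizing on $(B_6,g)$, and let $0\le\rho<1/16$. We call $u$ \emph{$(\eta,\rho)$-cylindrical} if $\|g-g_0\|_{C^4}\le\eta$ and if, on the part of\/ $\HH$ where $\rho/2\le r\le1$ and $|y|\le1$, it is represented by a centred pair with $|\xi|\le1$ and $|\nabla^jU|\le\eta$ for $j\le3$.
\end{defn}

Constants $C$, $C_j$ may depend on $\Phi$, on a bound for the energy, and on bounds for the higher derivatives of $g$ and $U$. They never depend on $\rho$.

We next find the equations satisfied by $(\xi,w)$. Put
$$
\cM\xi=r\Delta\xi+(b-1)\xi_r\,,\qquad
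\cL w=r^2\Delta w+(b+1)rw_r-Jw\,.
$$
Thus $\cL w=0$ is the Jacobi equation along $\Phi$. By a \emph{remainder} we mean a finite sum of smooth functions of
$$
(r,\ y,\ \xi,\ \omega,\ D\xi,\ \nabla D\xi,\ w,\ \nabla w,\ \nabla^2w)
$$
and of their integrals over $L$, possibly multiplied by fixed sections of $\cV$, subject to the following conditions. The functions are smooth up to $r=0$. When $g=g_0$, they do not involve $r,y,\xi$, and they vanish to second order at $U=0$. For other $g$, they differ from these by $O(\|g-g_0\|_{C^4})$ in $C^2$. So, if $\|g-g_0\|_{C^4}\le\eta$, a remainder $Q$ satisfies
\begin{equation}\label{eq:lip}
|Q(\xi',w')-Q(\xi,w)|_0\le C\eta\bigl(|\xi'-\xi|_0+|D\xi'-D\xi|_1+|w'-w|_2\bigr)
\end{equation}
for any two pairs with $|\xi|\le1$ and $|\nabla^jU|\le C\eta$ $(j\le3)$.

A \emph{test function of radius $\sigma$} will mean a smooth map $\psi:\overline\HH\to\R^k$ supported in a half-ball of radius $\sigma$ centred on $\pa\HH$. It need not vanish on $\pa\HH$.

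\begin{lem}\label{lem:eq}
There are remainders $Q_1,\dots,Q_4$ such that, if $u$ is $(\eta,\rho)$-cylindrical with $\eta$ small, then
\begin{equation}\label{eq:sys}
\cM\xi=Q_1\,,\qquad \cL w=Q_2\,.
\end{equation}
If $b=1$, then in addition, for every test function of radius $\sigma$ supported in $\{r<1,\ |y|<1\}$,
\begin{equation}\label{eq:bal}
\Bigl|\int_{r>\rho}\bigl((D\xi+Q_3)\cdot D\psi+Q_4\cdot\psi\bigr)\,dr\,dy\Bigr|\le C\rho\,\sigma^l\sup|D\psi|\,.
\end{equation}
\end{lem}

\pf In the coordinates $(r,y,\omega)$, the energy takes the form
\begin{equation}\label{eq:action}
\int\!\!\int_L F(r,y,\xi,\omega,D\xi,w,\nabla w)\,d\omega\ r^{b-1}\,dr\,dy\,,
\end{equation}
where $r,y,\xi$ enter $F$ only through the value of $g$ at $(\xi+r\omega,y)$. For $g=g_0$, the chain rule gives
$$
F={\textstyle\frac12}(1+\omega\cdot\xi_r)\Bigl(|d_Lv|^2+|R|^2+\bigl|rv_y-d_Lv(\xi_y^\top)-(\omega\cdot\xi_y)R\bigr|^2\Bigr),
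\quad R=\frac{rv_r-d_Lv(\xi_r^\top)}{1+\omega\cdot\xi_r}\,.
$$
Since $\Phi$ is stationary under variations of the domain, $\int_L\omega\,|d\varphi|^2=0$. Since $\varphi$ is harmonic, $\int_L(\omega\cdot a)\langle d\varphi,\nabla^Lw\rangle=-\int_L\langle T_a,w\rangle$. Hence, up to terms of third order,
\begin{equation}\label{eq:quad}
\int_LF=\cE(0)+{\textstyle\frac12}\int_L\Bigl(\langle Jw,w\rangle+|rDw-T_{D\xi}|^2-2\langle T_{\xi_r},w\rangle\Bigr).
\end{equation}

Any compactly supported variation of $(\xi,w)$, centred or not, defines a variation of $u$. So both Euler--Lagrange equations of \eqref{eq:action} hold. That for $\xi$ is
$$
r\dv P+(b-1)P_r=rP',\qquad\text{where}\quad P=\int_L\frac{\pa F}{\pa(D\xi)}\,,\quad P'=\int_L\frac{\pa F}{\pa\xi}\,,
$$
and $P_r$ is the $r$-component of $P$. By \eqref{eq:quad} and \eqref{eq:centred}, we have $A^{-1}P=D\xi+Q_3$ with $Q_3$ a remainder, and $Q_4=A^{-1}P'$ is also a remainder. This gives the first equation in \eqref{eq:sys}. By \eqref{eq:quad}, the linear part of the equation for $w$ is $\cL w-T_{\cM\xi}$. Substituting for $\cM\xi$ gives the second.

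Now let $b=1$, so that $m-2=l+1$. It is enough to prove \eqref{eq:bal} for $0<\rho\le\sigma$, since the integral vanishes for $\sigma<\rho$ and the case $\rho=0$ is a limit. Define a Lipschitz vector field $X$ as follows: $X=(\psi(r,y),0)$ at the point with coordinates $(r,y,\omega)$ when $r\ge\rho$, and $X=(\psi(\rho,y),0)$ in the tube $|x-\xi(\rho,y)|\le\rho$. The energy of $u\circ({\rm id}+tX)^{-1}$ has derivative zero at $t=0$. Outside the deformed tube this map is represented by $(\xi+t\psi,w)$, which contributes $\int_{r>\rho}(P\cdot D\psi+P'\cdot\psi)$ to the derivative. The part of the tube where $X\ne0$ is covered by $C(\sigma/\rho)^l$ balls of radius $\rho$, and by (A) each has energy at most $C\rho^{l+1}$. So the tube contributes at most $C\rho\,\sigma^l\sup|D\psi|$. Replacing $\psi$ by $A^{-1}\psi$ gives \eqref{eq:bal}. \eop

\section{Proof of the main theorem}

The analysis is contained in the following local statement. We fix a distance function which induces the $C^\infty$ topology on metrics on $\overline B_{10}\subset\R^m$.

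\begin{thm}\label{thm:local}
For each $\Lambda$ there is $\ep=\ep(\Lambda)>0$ with the following property. Let $g$ be within $\ep$ of $g_0$, and let $u$ be minimizing on $(B_{10},g)$. Let $\Phi$ be a cylinder with axis $x=0$ and density $\Theta_0\le\Lambda$ at the origin, such that $\|u-\Phi\|_{W^{1,2}(B_{10})}<\ep$. Suppose that
\begin{equation}\label{eq:noholes}
\text{for each } |y|\le3 \text{ there is } h(y) \text{ with } |h(y)|\le1 \text{ and } \Theta_u(h(y),y)>\Theta_0-\ep .
\end{equation}
Then $h$ is $C^\infty$ on $|y|<1$, and its graph is the singular set of $u$ in $\{|x|\le1,\ |y|<1\}$. On this graph the density is constant and the tangent maps are unique.
\end{thm}

No continuity of $h$ is assumed. Hypotheses like \eqref{eq:noholes}, which say that the singular set has no holes, go back to \cite{Si93}. We first show that topological dimension detects points at which \eqref{eq:noholes} holds.

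\medskip

\noindent{\it Proof of Theorem \ref{thm:main}, given Theorem \ref{thm:local}.} Let $\Sigma$ be the set of singular points near which $\Sing u$ is a smooth $l$-dimensional submanifold, with constant density and unique tangent maps. Then $Z=\Sing u\setminus\Sigma$ is closed. Suppose that $\dim Z\ge l$.

A countable union of compact sets of dimension at most $l-1$ has dimension at most $l-1$ \cite[Theorem III 2]{HW}. So some compact subset of $Z$, contained in a chart, has dimension at least $l$. Let $\Lambda$ bound the density on it, and let $\ep=\ep(\Lambda)$. As $\Theta_u$ is upper semicontinuous, each of the sets $\{j\ep/2\le\Theta_u<(j+1)\ep/2\}$ is $\sigma$-compact. Using the same theorem again, we find a compact set $Y\subset Z$ with $\dim Y\ge l$, on which $\Theta_u\le\Lambda$ and $\Theta_u$ varies by at most $\ep/2$.

By \cite[Theorem VI 2]{HW}, some continuous map $Y\to\R^l$ has a \emph{stable value}, that is, a value taken by all continuous maps uniformly close to it. Approximating, we obtain a smooth map $G:\R^m\to\R^l$ such that $G|_Y$ has a whole ball of stable values. By the area formula, we can choose one of these, say $0$, so that $Y\cap G^{-1}(0)$ is finite, and so that at each of its points Lemma \ref{lem:axis} applies and $dG|_V$ is invertible.

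Let $z$ be one of these points. Choose linear coordinates centred at $z$, orthonormal at $z$, in which $V=\{x=0\}$. Put
$$
Y_\rho=Y\cap\{|x|\le\rho,\ |y|\le3\rho\}.
$$
For all small $\rho$, the map $u(\rho\,\cdot)$ satisfies every hypothesis of Theorem \ref{thm:local} except possibly \eqref{eq:noholes}, with $\Phi$ one of the tangent maps at $z$. If $Y_\rho$ projected onto the disc $|y|\le3\rho$, then \eqref{eq:noholes} would hold too, and $z$ would lie in $\Sigma$. So the projection, being compact, omits an interior point $y_*$ of the disc.

Let $\pi$ be the radial retraction from $y_*$ onto the sphere $|y|=3\rho$. By Lemma \ref{lem:axis}, on $Y_\rho$ we have $|x|=o(\rho)$, so that $G(x,y)=dG_z(0,y)+o(\rho)$. Define
$$
\widetilde G(x,y)=G(x,y)+dG_z\bigl(0,\pi(y)-y\bigr)\quad\text{on } Y_\rho\,,
$$
and $\widetilde G=G$ on the rest of $Y$. The boundary of $Y_\rho$ in $Y$ lies in $\{|y|=3\rho\}$, so $\widetilde G$ is continuous. It differs from $G$ by $O(\rho)$. On $Y_\rho$ it equals $dG_z(0,\pi(y))+o(\rho)$, which is not zero for small $\rho$.

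Doing this at each point of $Y\cap G^{-1}(0)$, we obtain maps arbitrarily close to $G|_Y$ which omit $0$. This contradicts the stability of that value. \eop

We turn to Theorem \ref{thm:local}. By (B) and (C), the cylinders of density at most $\Lambda$ form a compact set. So it suffices to prove the conclusion for all large $i$ in the following situation:
\begin{equation}\label{eq:seq}
g_i\to g_0 \text{ smoothly},\quad u_i\to\Phi \text{ in } W^{1,2}(B_{10}),\quad
\text{\eqref{eq:noholes} holds for } u_i,h_i,\ep_i \text{ with } \ep_i\to0 .
\end{equation}
For $|y|\le3$ and $0<r\le1$, write
$$
z_i(y)=(h_i(y),y),\qquad u_{i,y,r}(z)=u_i(z_i(y)+rz),\qquad d_i(r,y)=\|u_{i,y,r}-\Phi\|_{L^2(B_1)}\,.
$$
Monotonicity shows that each $u_{i,y,r}$ is close to \emph{some} cone. The difficulty is that this cone might drift far from $\Phi$ as $r$ decreases. The proof runs as follows.

\step{1} If $u$ is $(\eta,\rho)$-cylindrical, then $r\pa_yU$ is bounded by a power of $r$ plus a power of $\rho/r$.

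\step{2} A slowly moving solution of the $y$-independent equation, with an error of that size, travels only a short distance.

\step{3} The cone does not drift: $d_i(r,y)\to0$ uniformly for $0<r\le1$ and $|y|\le2$.

\step{4} For each $j_0$, the function $h_i$ is of class $C^{j_0}$ near $0$ once $i$ is large enough.

\step{5} For a fixed large $i$, the blow-ups of $u_i$ at each point of the graph again satisfy \eqref{eq:seq}. Steps 3 and 4 then give uniqueness of the tangent maps and smoothness of $h_i$.

\section{Jacobi fields along cylinders}

If $Je=\mu e$, then $\cL(r^\gamma e)=0$ exactly when $\gamma^2+b\gamma=\mu$. The spectrum of $J$ is discrete and bounded below. So we can choose $s_0\in(0,\frac12)$ such that none of these roots $\gamma$ has real part in $(-s_0,0)$. Throughout this section, $0<s<s_0$.

\begin{lem}\label{lem:liouville}
If $\cL w=0$ and $|w|\le r^{-s}$ on $\HH\times L$, then $w=0$.
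\end{lem}

\pf Let $f(r,y)$ be the coefficient of $w$ with respect to an eigensection with eigenvalue $\mu$. Then
\begin{equation}\label{eq:mode}
f_{rr}+\frac{b+1}{r}f_r+\Delta_yf-\frac{\mu}{r^2}f=0\,,
\end{equation}
and $|\nabla^jf|\le C_jr^{-s}$ by interior estimates. Let $\nu^2=\mu+b^2/4$ with ${\rm Re}\,\nu\ge0$, and let $B_\nu$ be either of the modified Bessel functions $I_\nu$, $K_\nu$. For $\alpha\in C_c^\infty(\R^l\setminus\{0\})$, the function
$$
\phi(r,y)=r^{-b/2}\int_{\R^l}\alpha(\lambda)\,B_\nu(r|\lambda|)\,e^{{\rm i}\lambda\cdot y}\,d\lambda
$$
solves \eqref{eq:mode} and is a Schwartz function of $y$. Therefore
\begin{equation}\label{eq:wronski}
r^{b+1}\int_{\R^l}(f_r\phi-f\phi_r)\,dy
\end{equation}
does not depend on $r$.

For $K_\nu$, the $L^1$ norms in $y$ of $\phi$ and $r\phi_r$ decay exponentially as $r\to\infty$. For $I_\nu$, they are $O(r^{-b/2})$ as $r\to0$, so that \eqref{eq:wronski} is $O(r^{b/2-s})$, with $b/2>s$. In both cases \eqref{eq:wronski} is zero.

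The Wronskian of $I_\nu$ and $K_\nu$ never vanishes. So, given $r_0$, we can add two such functions $\phi$ to arrange that $\phi(r_0,\cdot)=0$ while the Fourier transform of $\phi_r(r_0,\cdot)$ is any prescribed element of $C_c^\infty(\R^l\setminus\{0\})$. It follows that the Fourier transform of $f(r_0,\cdot)$ is supported at the origin. Being bounded, $f(r_0,\cdot)$ is constant.

Thus $f$ is a combination of the two powers $r^\gamma$, or of $r^\gamma$ and $r^\gamma\log r$ for a double root. As ${\rm Re}\,\gamma\ne-s$, the bound $|f|\le Cr^{-s}$ on $(0,\infty)$ forces $f=0$. \eop

For $\zeta:\HH\to\R^k$ and a section $w$ over $\HH\times L$, put
$$
\|(\zeta,w)\|_s=\sup_\HH\,r^s\bigl(|D\zeta|_1+|w|_2\bigr).
$$
If $b\ge2$, put $\beta_s(\zeta)=0$. If $b=1$, let $\beta_s(\zeta)$ be the least constant such that
$$
\Bigl|\int_\HH D\zeta\cdot D\psi\Bigr|\le\beta_s(\zeta)\,\sigma^{l+1-s}\sup|D\psi|
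$$
for all $\sigma$ and all test functions of radius $\sigma$. This measures the failure of a Neumann condition at $r=0$.

\begin{prop}\label{prop:linear}
There is $C=C(\Phi,s)$ such that every smooth pair with $\|(\zeta,w)\|_s<\infty$ satisfies
$$
\|(\zeta,w)\|_s\le C\Bigl(\sup_\HH\,r^s\bigl(|\cM\zeta|_0+|\cL w|_0\bigr)+\beta_s(\zeta)\Bigr).
$$
\end{prop}

\pf Near a point $(r_0,y_0)$, apply the interior Schauder estimates to $w$ and to $(\zeta-\zeta(r_0,y_0))/r_0$. They show that it is enough to bound $\sup r^s|w|$ and $\sup r^s|D\zeta|$. We treat these separately.

If the bound for $w$ failed, there would be $w_i$ with $\sup r^s|w_i|=1$ and $\sup r^s|\cL w_i|_0\to0$. After a translation in $y$ and a dilation, we may assume that $\sup_L|w_i(1,0,\cdot)|\ge\frac12$. A subsequence converges in $C^2_{\rm loc}$, and the limit contradicts Lemma \ref{lem:liouville}.

If the bound for $\zeta$ failed, we would obtain in the same way, after subtracting constants, a non-constant limit with $\dv(r^{b-1}D\zeta)=0$ and $|D\zeta|\le r^{-s}$. It satisfies
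$$
\int_\HH r^{b-1}D\zeta\cdot D\psi=0
$$
for every test function. For $b\ge2$, this is because the boundary term at height $r$ is $O(r^{b-1-s})$. For $b=1$, it follows from $\beta_s(\zeta_i)\to0$ by dominated convergence.

Hence $\zeta(|x'|,y)$ is a weakly harmonic function of $(x',y)\in\R^b\times\R^l$. Its gradient is harmonic, and has mean value $O(R^{-s})$ on balls of radius $R$. So the gradient is zero, a contradiction. \eop

\section{Proof of steps 1 to 5}

\noindent{\bf Step 1.} {\it Fix $s\in(0,s_0)$. If $\eta$ is small enough and $u$ is $(\eta,\rho)$-cylindrical, then
\begin{equation}\label{eq:tang}
|\nabla^j(r\pa_yU)|\le C_j\bigl(r^{s/4}+(\rho/r)^{s/4}\bigr)\qquad(2\rho\le r\le{\textstyle\frac18},\ \ |y|\le{\textstyle\frac18},\ \ j\ge0).
\end{equation}}

\pf If $\rho>0$, we first extend the pair to all $r\in(0,1]$. Let $\varrho\ge\frac12$ be a fixed smooth non-decreasing function which is constant near $0$, with $\varrho(t)=t$ for $t\ge1$. Replace the argument $r$ of $\xi$ and $w$ by $\rho\,\varrho(r/\rho)$. The new pair has $|\nabla^jU|\le C\eta$ for $j\le3$. It satisfies \eqref{eq:sys} up to errors which are bounded in $|\cdot|_0$ and vanish for $r\ge\rho$. In \eqref{eq:bal} we may integrate over all $r>0$, with the bound $C\min(\rho,\sigma)\,\sigma^l\sup|D\psi|$.

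Choose $\chi\in C^\infty(\overline\HH)$, supported in $\{r<\frac12,\ |y|<\frac12\}$ and equal to $1$ on $\{r\le\frac14,\ |y|\le\frac14\}$. For small $a\in\R^l$, put
$$
\tau_a(r,y)=(r,\ y+\chi(r,y)a),\qquad(\xi_a,w_a)=(\xi,w)\circ\tau_a\,.
$$
The diffeomorphism $\tau_a$ preserves $r$ and is smooth up to $r=0$. So it transforms both $D$ and $\nabla$ by smooth matrices of the form $I+O(|a|)$. Changing variables, we find
\begin{equation}\label{eq:sysa}
\begin{gathered}
\cM\xi_a=Q_1^a(\xi_a,w_a)+O(\rho^sr^{-s}),\qquad
\cL w_a=Q_2^a(\xi_a,w_a)+O(\rho^sr^{-s}),\\
\int_\HH\bigl((D\xi_a+Q_3^a)\cdot D\psi+Q_4^a\cdot\psi\bigr)=O\bigl(\rho^s\sigma^{l+1-s}\sup|D\psi|\bigr)\quad\text{if } b=1 .
\end{gathered}
\end{equation}
The errors in the first line are measured in $|\cdot|_0$. The $Q_j^a$ are smooth expressions in $a$ and in the same variables as the $Q_j$. They equal $Q_j$ when $a=0$, and also outside the support of $\chi$.

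The difference
$$
X(a)=(\xi_a-\xi,\ w_a-w)
$$
is supported in the support of $\chi$, and we extend it by zero to $\HH$. It has finite norm $\|X(a)\|_s$, since $U$ and its derivatives are bounded. Integration in $r$ gives $\sup|\xi_a-\xi|\le C\|X(a)\|_s$. So, by \eqref{eq:lip},
$$
\sup r^s\,|Q_j^a(\xi_a,w_a)-Q_j(\xi,w)|_0\le C\eta\|X(a)\|_s+C|a|\,.
$$

Subtract from \eqref{eq:sysa} the same equations for $a=0$. When estimating $\beta_s(\xi_a-\xi)$, we need only use test functions with $\sigma\le2$ supported in $\{r<1,\ |y|<1\}$. Indeed, we can multiply $\psi$ by a fixed cut-off function equal to $1$ on the support of $\chi$, after subtracting the constant $\psi(0,0)$ if $\sigma>2$. Proposition \ref{prop:linear} now gives
$$
\|X(a)\|_s\le C\eta\|X(a)\|_s+C(|a|+\rho^s).
$$
For small $\eta$, we conclude that
\begin{equation}\label{eq:diff}
\|X(a)\|_s\le C(|a|+\rho^s).
\end{equation}

In particular, for $\rho\le r\le\frac14$, $|y|\le\frac14$ and $|a|\le r$, we have
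$$
|U(r,y+a)-U(r,y)|\le C\delta\,,\qquad\text{where }\ \delta=r^s+(\rho/r)^s ;
$$
if $a$ is too large for \eqref{eq:diff}, this is trivial. All the derivatives $\nabla^jU$ are bounded. So one interpolation gives $|r\pa_yU|\le C\delta^{1/2}$, and a second gives $|\nabla^j(r\pa_yU)|\le C_j\delta^{1/4}$. \eop

For the next step, take $g=g_0$, $\xi=0$ and $w=f(t,\omega)$ with $r=e^{-t}$. Then \eqref{eq:action} becomes $\int e^{-bt}\cF(f,f')\,dt$ per unit volume in $y$. Here $\cF(f,0)=\cE(f)$, and the integrand of $\cF$ is even and uniformly convex in $f'$ near $0$. We write $\cF_f$ and $\cF_{f'}$ for the $L^2$ gradients, and $\|\cdot\|$ for the norm of $L^2(L)$. The following is a form of the argument of \cite{Si83} which allows an error at both ends of the interval.

\step{2} {\it Let $c>0$, $t_*\ge1$ and $0<\delta<1$. Let $f$ be a section over $[0,t_*]\times L$ which is sufficiently small in $C^3$, with bounds on its derivatives of every order. Suppose that $\|f'\|\le\delta$ and that
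\begin{equation}\label{eq:ode}
\Bigl\|\frac{d}{dt}\cF_{f'}-b\,\cF_{f'}-\cF_f\Bigr\|\le e(t):=\delta\bigl(e^{-ct}+e^{-c(t_*-t)}\bigr).
\end{equation}
Then $\int_0^{t_*}\|f'\|\,dt\le C\delta^{\theta/2}$, where $C$ does not depend on $t_*$ or $\delta$.}

\medskip

\pf Let $W_0=\cF-\langle\cF_{f'},f'\rangle-\cE(0)$. By \eqref{eq:ode},
$$
W_0'\le-b\langle\cF_{f'},f'\rangle+e\|f'\|\le-c_1\|f'\|^2+C_1e^2
$$
with $c_1>0$. Put $W=W_0-(C_1+c_1)\int_{t_*/2}^te^2$. The integral is at most $Ce(t)^2$ in absolute value, on either side of $t_*/2$. Hence
\begin{equation}\label{eq:W}
W'\le-c_1(\|f'\|^2+e^2),\qquad |W|\le|\cE(f)-\cE(0)|+C(\|f'\|^2+e^2).
\end{equation}

Divide $[0,t_*]$ into intervals $I_j$ of lengths between $1$ and $2$, and define $n_j>0$ by $n_j^2=\int_{I_j}(\|f'\|^2+e^2)$. Then $n_j\le C\delta$, and $e\le Cn_j$ on $I_j$. For any $\gamma<1$, interpolation gives $\|f'\|_{C^1(I_j\times L)}\le C_\gamma n_j^\gamma$. By \eqref{eq:ode}, the same bound holds for $\|\operatorname{grad}\cE(f)\|$ on $I_j$. Taking $\gamma$ near $1$, we deduce from (D) and \eqref{eq:W} that
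$$
|W|^{1-\theta/2}\le Cn_j\quad\text{on } I_j\,.
$$

Across $I_j$, the function $W$ decreases by at least $c_1n_j^2$. So ${\rm sign}(W)|W|^{\theta/2}$ decreases by at least $n_j/C$. Summing over $j$, we obtain
$$
\int_0^{t_*}\|f'\|\,dt\le2\sum_jn_j\le C\bigl(|W(0)|^{\theta/2}+|W(t_*)|^{\theta/2}\bigr)\le C\delta^{\theta/2},
$$
as required. \eop

\step{3} {\it Assume \eqref{eq:seq}. Then $d_i\to0$ uniformly on
$$
\Omega=\{(r,y):0<r\le1,\ |y|\le2+\sqrt r\,\}.
$$
Consequently, for any $\eta>0$ and all large $i$, the map $u_i$ is represented on $\Omega$ by a centred pair with $|\xi-h_i|\le\eta r$ and $|\nabla^jU|\le\eta$ for $j\le3$. Its singular set in $\{|x|\le1,\ |y|\le2\}$ is the graph of $h_i$.}

\medskip

\pf (a) \emph{Limits of rescalings.} For large $i$ the points $z_i(y)$ are singular, so $h_i\to0$ uniformly by (B). Hence $\Theta_{u_i}(z_i(y),1)\to\Theta_0$ uniformly for $|y|\le3$. By (A) and \eqref{eq:noholes}, the same is true of $\Theta_{u_i}(z_i(y),r)$, uniformly for $0<r\le1$. So any limit of maps $u_{i,y_i,r_i}$ is a cone of density $\Theta_0$ if $r_i\to0$. It is $\Phi$ if the $r_i$ stay away from $0$.

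(b) \emph{Coordinates.} Fix a small $\eta<\kappa/2$. A cone which agrees with $\Phi$ on $B_1$ is $\Phi$. So, by (a) and (B), there is $\delta_0>0$ such that, for large $i$, Lemma \ref{lem:centre} applies at $z_i(y_0)$ and scale $r_0$ whenever $d_i(r_0,y_0)\le\delta_0$. Elliptic regularity then gives uniform bounds on all higher derivatives.

Suppose that $d_i\le\delta_0$ on $\Omega\cap\{r\ge r_*\}$, for some $r_*\ge0$. The lemma defines $\xi$ at each point $(r_0,y_0)$ of this set. Using the scales between $r_0$ and $1$ at $y_0$, we see that $u_i$ is smooth on
\begin{equation}\label{eq:reg}
\{(x,y):\kappa r_0/10\le|x-h_i(y_0)|\le2,\ \ |y-y_0|\le r_0\}.
\end{equation}
Hence $|h_i(y)-h_i(y_0)|<\kappa r_0/10$ for $|y-y_0|\le r_0$. By the uniqueness in Lemma \ref{lem:centre}, the definitions of $\xi$ at nearby points agree. We obtain a smooth centred pair on $\Omega\cap\{r\ge r_*\}$, with the bounds stated in that lemma. Taking $r_*=0$ shows that the last two assertions of Step 3 follow from the first.

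Suppose that the first assertion is false. After decreasing $\delta_0$ and passing to a subsequence, we can choose $(r_i,y_i)\in\Omega$ with
\begin{equation}\label{eq:bad}
d_i(r_i,y_i)>\delta_0\,,\qquad d_i\le\delta_0\ \text{ on }\ \Omega\cap\{r\ge2r_i\}.
\end{equation}
By (a), $r_i\to0$, and we may assume that $u_{i,y_i,r_i}$ converges to a cone $\Psi\ne\Phi$.

(c) \emph{Approximate translation invariance.} Let $K$ be a large constant. For $Kr_i\le r\le1/K$, put
$$
\rho=\max\bigl(\sqrt{rr_i},\ r^{3/2}\bigr),\qquad\lambda=\sqrt\rho/4 .
$$
Since $\rho\ge\sqrt K\,r_i$, we have $\rho/2\ge2r_i$ and $\sqrt{r_i}+\lambda\le\sqrt{\rho/2}$. So the points $(r',y)$ with $\rho/2\le r'\le\lambda$ and $|y-y_i|\le\lambda$ lie in the part of $\Omega$ controlled by \eqref{eq:bad}. This is the reason for the shape of $\Omega$.

Thus $u_{i,y_i,\lambda}$ is $(\eta,\rho/\lambda)$-cylindrical. Also $r/\lambda\le4r^{1/4}$ and $\rho/r\le\sqrt{r_i/r}+\sqrt r$. With $c=s/16$, Step 1 gives
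\begin{equation}\label{eq:e}
|\nabla^j(r\pa_yU)|\le C_je_i(r),\quad e_i(r)=r^c+(r_i/r)^c\qquad(Kr_i\le r\le1/K,\ |y-y_i|\le r).
\end{equation}

Let $p_i=\xi_y(\sqrt{r_i},y_i)$. We have $r\pa_r\xi_y=r\pa_y\xi_r$, and the integral of $e_i(r')/r'$ between $\sqrt{r_i}$ and $r$ is at most $Ce_i(r)$. So $|\nabla^j(\xi_y-p_i)|\le C_je_i(r)$ on the same set. Differentiating \eqref{eq:rep} in $y$ gives
\begin{equation}\label{eq:Pi}
r(\pa_y+p_i\cdot\pa_x)u_i=rv_y+(p_i-\xi_y)\cdot r\pa_xu_i\,.
\end{equation}
Therefore the scaled derivatives of $u_i$ along the plane $\Pi_i=\{(p_iy,y)\}$ are $O(e_i)$, as are their further scaled derivatives.

(d) \emph{The normal slice.} Choose a linear isometry $O_i$ from $(\R^m,g_0)$ to $\R^m$ with the constant metric $g_i(z_i(y_i))$, which takes $\{x=0\}$ to $\Pi_i$ and satisfies $|O_i-I|\le C\eta$. We may assume that $O_i\to O$. Define $f_i$ by
$$
u_i\bigl(z_i(y_i)+O_i(r\omega,y')\bigr)=\exp_{\varphi(\omega)}f_i(r,y',\omega)\qquad\bigl(2Kr_i\le r\le1/(2K),\ \ |y'|\le r/10\bigr).
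$$
If $\eta$ and $\delta_0$ were chosen small, then $f_i$ is as small in $C^3$ as Step 2 requires. By (c), $r\pa_{y'}f_i$ and its scaled derivatives are $O(e_i)$. In the new coordinates, the metric at scale $r$ differs from $g_0$ by $O(r)$. So the harmonic map equation shows that $f_i(\cdot,0,\cdot)$ satisfies the $y$-independent Euclidean equation with error $O(e_i)$.

By (a), we can choose $K_i\to\infty$ so slowly that
$$
K_i^2r_i\to0\,,\qquad u_{i,y_i,1/K_i}\to\Phi\,,\qquad u_{i,y_i,K_ir_i}\to\Psi\,.
$$
Put $r=e^{-t}/K_i$ for $0\le t\le t_*=-\log(K_i^2r_i)$. Then $e_i=K_i^{-c}(e^{-ct}+e^{-c(t_*-t)})$. Moreover $\|\pa_tf_i\|\to0$ uniformly at $y'=0$, because all limits of rescalings are cones. So Step 2 applies with $\delta\to0$. It shows that $\Phi\circ O$ and $\Psi\circ O$ agree on the sphere $\{|x|=1,\ y'=0\}$.

Both maps are homogeneous. Both are independent of $y'$ where $|y'|<|x|/10$, since $e_i\to0$ at the two ends of the interval. So they agree on an open set, and $\Psi=\Phi$ by (C). This contradicts \eqref{eq:bad}. \eop

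\step{4} {\it Assume \eqref{eq:seq}, and let $j_0\ge1$. Then $h_i$ is of class $C^{j_0}$ on $|y|<\frac14$ for all large $i$.}

\medskip

\pf Choose $s>0$ with $j_0s<s_0$. We shall use Proposition \ref{prop:linear} with the weights $s,2s,\dots,j_0s$. By Step 3, $u_i$ is $(\eta,0)$-cylindrical, with $\eta$ as small as these finitely many applications require.

We use the notation of Step 1, with $a$ restricted to a line. As $\rho=0$, there are no errors in \eqref{eq:sysa}. For $r>0$, $X(a)$ is smooth in all its variables. We claim that, uniformly for small $a$,
\begin{equation}\label{eq:high}
\|\pa_a^jX(a)\|_{js}\le C\qquad(1\le j\le j_0).
\end{equation}
Note that such a bound also controls $\sup|\pa_a^j\xi_a|$, by integration in $r$.

For $j=1$, subtract the equations \eqref{eq:sysa} for two values $a$, $a'$. The proof of \eqref{eq:diff} gives $\|X(a')-X(a)\|_s\le C|a'-a|$, and we let $a'\to a$.

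Suppose that \eqref{eq:high} holds up to order $j<j_0$. Differentiate \eqref{eq:sysa} $j$ times in $a$; this is allowed under the integral sign because $r^{-js}$ is integrable. The $j$th derivative of each $Q^a$ has the form
$$
\ell_a(\pa_a^jX)+R_a\,.
$$
Here $\ell_a$ is the linearization of $Q^a$ at $(\xi_a,w_a)$, which has norm at most $C(\eta+|a|)$ in the sense of \eqref{eq:lip}. The term $R_a$ is a sum of bounded multilinear expressions, depending smoothly on $a$ and $(\xi_a,w_a)$, in derivatives $\pa_a^{j_1}X,\dots,\pa_a^{j_q}X$ with $1\le j_\nu<j$ and $\sum j_\nu\le j$.

Now take difference quotients between $a$ and $a'$, and let $X'$ be that of $\pa_a^jX$. Then $\|X'\|_{(j+1)s}$ is finite, because $X'$ is supported in $r\le\frac12$ and \eqref{eq:high} holds. By the induction hypothesis and the mean value theorem, the difference quotient of the displayed expression is
$$
\ell_a(X')+O(r^{-(j+1)s})
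$$
in $|\cdot|_0$, uniformly in $a'$. Proposition \ref{prop:linear} gives
$$
\|X'\|_{(j+1)s}\le C(\eta+|a|)\|X'\|_{(j+1)s}+C .
$$
Absorbing the first term and letting $a'\to a$ proves \eqref{eq:high} for $j+1$.

Where $\chi=1$, differentiation in $a$ is differentiation in $y$. As the line was arbitrary, we have $|\pa_y^j\xi_r|\le Cr^{-js}$ there, for $j\le j_0$. This is integrable in $r$. So $\xi(r,\cdot)$ converges in $C^{j_0}$ as $r\to0$, and its limit is $h_i$. \eop

\step{5} {\it Assume \eqref{eq:seq}. Then the conclusion of Theorem \ref{thm:local} holds for all large $i$.}

\medskip

\pf Fix a small $\eta$ and a large $i$, and drop the index $i$. Step 3 identifies the singular set with the graph of $h$. Let $|y_0|<1$ and $z_0=(h(y_0),y_0)$.

Apply Step 1 about $z_0$ with $\rho=0$. It gives $|r\pa_r\xi_y|+|rv_y|\le Cr^{s/4}$ near $(0,y_0)$. So $\xi_y$ extends continuously to $r=0$, and $h$ is $C^1$ with $|dh|\le\eta$. Let $\Pi$ be the tangent plane to the graph at $z_0$. With $dh(y_0)$ in place of $p_i$, the right-hand side of \eqref{eq:Pi} tends to zero as $(r,y)\to(0,y_0)$. Hence every tangent map at $z_0$ is a cylinder with axis $\Pi$.

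Choose a linear isometry $O$ adapted to $\Pi$ and $g(z_0)$, as in Step 3(d). In these coordinates, the link of such a tangent map is a harmonic map $C^3$-close to $\varphi$. By (D), it has the same energy as $\varphi$. So $\Theta_u(z_0)=\Theta_0$, and this holds for every $|y_0|<1$.

Now take $\lambda_j\to0$ such that $u(z_0+\lambda_jO\,\cdot)$ converges to a cylinder $\Psi$. In the new coordinates the singular set is still, near the origin, a graph of small slope, and the density on it is $\Theta_0$. So this sequence satisfies \eqref{eq:seq} with $\Psi$ in place of $\Phi$.

Step 3 for this sequence, at $y=0$, shows that $u(z_0+\lambda O\,\cdot)\to\Psi$ as $\lambda\to0$. Thus the tangent map is unique. Step 4 shows that, for each $j_0$, the singular set is a $C^{j_0}$ submanifold in some neighbourhood of $z_0$. As $z_0$ and $j_0$ are arbitrary, $h$ is $C^\infty$. \eop

This completes the proofs of Theorems \ref{thm:local} and \ref{thm:main}.

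\section{From energy to area}

We now prove Theorem \ref{thm:area}. Put $l=n-7$ and let $x$ range over $\R^8$. If $l=0$, the singular set is discrete, and the variable $y$ and Steps 1 and 4 are simply absent. We measure closeness by a distance which induces varifold convergence, and we let $\Theta(z,\rho)$ be the ratio of the area in $B_\rho(z)$ to that of a flat $n$-disc. We go through the properties of minimizing maps which were used above.

\medskip

\noindent\emph{The standard theory.} Property (A) is the monotonicity formula. Regular points now have density $1$, and singular points have density bounded away from $1$.

Property (B) is replaced by the theorems of R.~Schoen and L.~Simon \cite{SS}. A sequence of stable minimal hypersurfaces with locally bounded area has a subsequence which converges, as varifolds, to a stable minimal hypersurface with integer multiplicities. The singular set of the limit has Hausdorff dimension at most $n-7$. Near a regular point of the limit, the hypersurfaces are unions of disjoint graphs which converge smoothly.

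It follows that a limit cone invariant in $l+1$ directions is a multiple of a hyperplane. A singular limit cone invariant in $l$ directions has the form
$$
\Phi=q\,(\mathbf C\times\R^l),
$$
where $q$ is a positive integer and $\mathbf C\subset\R^8$ is a non-flat cone over a smooth closed embedded minimal hypersurface $L\subset S^7$. Indeed, $L$ is connected, as any two closed minimal hypersurfaces in a sphere meet. These are now the cylinders, and the assertions of (C) on homogeneity and invariance hold for all stationary varifolds.

Let $\nu$ be a unit normal to $L$ in $S^7$. For a function $w$ on $L$, put
$$
v=\omega\cos w+\nu\sin w\,,
$$
and let $\cE(w)$ be the volume of $v(L)$. Then (D) holds by \cite[Theorem 3]{Si83}. The analogue of (E) for stationary integral varifolds is proved in \cite{NV2}. So Lemma \ref{lem:axis} holds, and the argument of Section 3 reduces Theorem \ref{thm:area} to the analogue of Theorem \ref{thm:local}.

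\medskip

\noindent\emph{The coordinates.} Where a rescaling of $S$ is close to $\Phi$, it consists away from the axis of $q$ graphs over $\mathbf C\times\R^l$. These \emph{sheets} are ordered by $\nu$. So each is single-valued, and their numbering is consistent on overlapping regions. We treat each sheet separately, and say that $(\xi,w)$ represents it if it is parametrized by
$$
(r,y,\omega)\mapsto\bigl(\xi(r,y)+r\,v(r,y,\omega),\ y\bigr).
$$
Let $\cV$ be the trivial line bundle, $J$ the Jacobi operator of $L$ in $S^7$, and
$$
T_a=-a\cdot\nu\quad(a\in\R^8),\qquad b=7 .
$$
Since $\mathbf C$ has an isolated singularity, it has no translation invariance, and $A$ is invertible. For the cylinder itself and $r=1$, the derivative of $w$ with respect to the centre $\xi$ is $a\mapsto T_a$. So Lemma \ref{lem:centre} holds.

\medskip

\noindent\emph{The equations.} The area of a sheet has the form \eqref{eq:action}. For $g=g_0$,
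$$
F={\rm Jac}(v)\,\Bigl((1+\xi_r\cdot v)^2+\bigl((\xi_r+rv_r)\cdot\nu_1\bigr)^2\Bigr)^{1/2}\Bigl(1+\bigl|(\xi_y+rv_y)\cdot\nu_2\bigr|^2\Bigr)^{1/2},
$$
where $\nu_1$ is the normal to $v(L)$ in $S^7$, and $\nu_2$ is the normal in $\R^8$ to the slice $y={\rm const}$. Both equal $\nu$ when $U=0$. As $L$ is minimal, $\int_L\omega=0$ and ${\rm Jac}(v)-1$ vanishes to second order. Hence $\int_L{\rm Jac}(v)\,a\cdot v=-\int_LT_aw$ up to terms of second order in $w$. So \eqref{eq:quad} holds exactly as written, and \eqref{eq:sys} follows as before. Since $b\ge2$, we do not need \eqref{eq:bal}.

\medskip

\noindent\emph{The five steps.} Section 4 and Steps 1 and 4 use only \eqref{eq:sys} and the bounds on the pair. Step 2 uses only (D) and the evenness and convexity of the integrand in $f'$, which are clear from the formula for $F$.

In Steps 3 and 5, formula \eqref{eq:Pi} is replaced by the remark that the vectors $(\xi_{y_j}+rv_{y_j},\,\pa_{y_j})$ are tangent to the sheet. The normal components of the vectors of $\Pi_i$ are therefore controlled by $\xi_y-p_i$ and $rv_y$. In the coordinates $O_i$, these components control $r\pa_{y'}f_i$.

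Carrying out Step 3 for all $q$ sheets shows that $\Psi$ contains an open piece of $\mathbf C\times\R^l$ with multiplicity $q$. The regular part of $\mathbf C\times\R^l$ remains connected when $\Sing\Psi$ is removed. So analytic continuation gives $\Psi\ge\Phi$. The two cones have the same density, hence $\Psi=\Phi$, which is the required contradiction.

In Step 5, the plane $\Pi$ is tangent to the graph of $h$, so it is the same for all sheets. Each tangent cone is thus a cylinder with axis $\Pi$. By (D), the link of each of its $q$ sheets has the same volume as $L$, so its density is $\Theta_0$. The rest of Step 5 is unchanged, and Theorem \ref{thm:area} is proved.

\section{Topological singularities}

In this section $k=3$, and $\Sigma$ is the set defined in Section 3.

\medskip

\noindent{\it Proof of Corollary \ref{cor:top}.} Let $B$ be an open coordinate ball which does not meet $\Sigma$, and put $Y=B\cap\Sing u$. By Theorem \ref{thm:main}, $\dim Y\le m-4$. Alexander duality gives
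$$
H_2(B\setminus Y;\mathbb Z)\cong\check H_c^{m-3}(Y;\mathbb Z)=0 .
$$
Since $\cH^{m-2}(Y)=0$, the set $B\setminus Y$ is connected and simply connected. By the Hurewicz theorem, $\pi_2(B\setminus Y)=0$. So $B$ contains no topological singularity. \eop

\noindent{\it Proof of Corollary \ref{cor:CP}.} We may assume that $m\ge4$. Normalize the holomorphic sectional curvature to be $1$. By \cite[Theorem 1.1]{GGZ}, which extends the result of \cite{BCL} for $\CP^1$, the link of a cylinder is an isometric embedding of the unit sphere $S^2$. As it is also minimal, the Gauss equation shows that its image is a projective line. So all links have degree $\pm1$, and all cylinders have the same density $\Theta_0$.

Let $Z'$ be the set of singular points at which no tangent map is a cylinder. It has Hausdorff dimension at most $m-4$ \cite[\S 3.4]{SiB}. It is enough to show that $Z\subset Z'$.

At a singular point outside $Z'$, take a rescaling of $u$ which is close to a cylinder. For each $|y|\le3$, it has degree $\pm1$ on the boundary of the disc $\{|x|\le1\}\times\{y\}$. So this disc contains a singular point. For almost every $y$ the disc misses the rescaled set $Z'$, and so contains a point of density $\Theta_0$. By upper semicontinuity, \eqref{eq:noholes} holds for every $y$. Theorem \ref{thm:local} now shows that the point lies in $\Sigma$. \eop

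\end{document}
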